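\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\CO}{\mathcal O}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CI}{\mathcal I}
\newcommand{\BF}{\mathbb F}
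\newcommand{\BK}{\mathbb K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Springer's hypothesis and endoscopy]{Springer's hypothesis and endoscopic character identities over arbitrary local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stability and the endoscopic character identities for Kaletha's regular supercuspidal $L$-packets over an arbitrary non-archimedean local field, under a condition on the residue field that depends only on the root system. Fintzen, Kaletha and Spice had proved them in characteristic zero, for $p$ larger than a multiple of the ramification index. The new ingredient is a positive-depth Springer hypothesis which needs no exponential map. It computes a supercuspidal character on topologically unipotent elements by alternating Fourier transforms with multiplication by the characters of a Howe factorization.
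\end{abstract}

\maketitle

\section{Introduction}

Springer's hypothesis, proved by Kazhdan \cite{Kaz77}, identifies the Green functions of a finite reductive group with Fourier transforms of orbits in its Lie algebra. For $p$-adic groups, it brings supercuspidal characters within reach of Waldspurger's theorem that the Fourier transform commutes with endoscopic transfer. This was exploited in depth zero in \cite{KV06,DR09,Kal11}; see \cite{BV21} for a geometric approach in equal characteristic. In positive depth, Kaletha \cite{Kal19} attached $L$-packets to regular supercuspidal parameters. Fintzen, Kaletha and Spice \cite{FKS23} proved the endoscopic character identities for them, using the character formula of \cite{Spi21}. Their field is a finite extension of $\mathbb Q_p$ with $p\ge(2+e)n$, where $e$ is the ramification index and $n$ is the dimension of a faithful representation. This makes the exponential converge on all topologically nilpotent elements. The twisted identities of \cite{Oi26} are subject to a restriction of the same kind.

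The study of these identities is a stated motivation for the character sheaves of Bezrukavnikov and Chan \cite{BC24}. From such sheaves, a positive-depth Springer hypothesis was deduced by Chan and Oi \cite{CO25} for generic characters, and by Ivanov, Nie and Yu \cite{INY25} for arbitrary ones. These results also use the exponential, and their statements cannot survive without it. Over $\BF_q((\varpi))$ a character of a torus may have order $p^2$ on topologically unipotent elements, whereas every character of the Lie algebra has order dividing $p$.

In this paper we find a form of Springer's hypothesis that holds over every local field and in every depth. We deduce the endoscopic character identities over function fields and over $p$-adic fields of arbitrary ramification.

\subsection{Notation}
Let $k$ be a non-archimedean local field with residue field $\BF_q$ of characteristic $p$. Let $G$ be a connected reductive $k$-group, split by a tame extension, with absolute root system $\Phi$ and Weyl group $W$. In the introduction we assume
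\[p\nmid 2|W|\qquad\text{and}\qquad 2q\ge|\Phi|.\]
The second condition serves only to produce a regular element in the Lie algebra of a finite torus; see \S\ref{sec:howe}. Let $T\subseteq G$ be an elliptic maximal torus. Let $\phi$ be a character of $T(k)$ with Howe factorization $(G^i,\phi_i,r_i)_{-1\le i\le d}$, such that $T$ is maximally unramified in $G^0$.

\subsection{Springer's hypothesis without the exponential}
We use an algebraic equivariant map $\lambda\colon G\to\Lie G$, a quasi-logarithm in the sense of \cite{KV06}. It identifies topologically unipotent elements with topologically nilpotent ones. Write $f^\lambda$ for the transport of a function or distribution $f$ along this bijection, extended by zero. Yu's construction \cite{Yu01} attaches to $\phi$ a representation of each $G^i(k)$. Transporting its character gives a distribution $Q_i$ on $\fg^i$, the \emph{Green distribution}. In \S\ref{sec:generic} we define an operator $\Ind_{G^{i-1}}^{G^i}$ purely in terms of Lie algebras. It takes the Fourier transform of the $G^{i-1}(k)$-orbit of a generic element to the Fourier transform of its $G^i(k)$-orbit.

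\begin{theorem}[see Theorems \ref{thm:springer} and \ref{thm:green}]\label{thm:A}
For $0\le i\le d$ we have
\[Q_i=\phi_i^\lambda\cdot\Ind_{G^{i-1}}^{G^i}Q_{i-1},\]
where $Q_{-1}$ is an additive character of a lattice in $\ft$.
\end{theorem}

The shape of this recursion is that of the iterated inductions in \cite{BC24,INY25}. The proof uses only the Weil representation and the classical Springer hypothesis. The function $\phi_i^\lambda$ is not an additive character, so the recursion does not collapse to a single orbit. But $\phi_i^\lambda$ is a stable function, and this is all that endoscopy requires. We deduce in Theorem \ref{thm:transfer} that Green distributions are compatible with endoscopic transfer.

\subsection{Application: endoscopic character identities}
Let $\varphi$ be a regular supercuspidal parameter for $G$. Its $L$-packet consists of representations $\pi_j$, indexed by the rational classes $j$ of admissible embeddings of an elliptic torus $T$ in $G$, and its centralizer is $\widehat T^\Gamma$ \cite[\S5]{Kal19}. Put $S\Theta_\varphi=\sum_j\Theta_{\pi_j}$. All characters are normalized by the square root of the Weyl discriminant.

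\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:B}
The field $k$ may have any characteristic and any ramification, and $\varphi$ may have any depth.
\begin{enumerate}
\item The function $S\Theta_\varphi$ is stable.
\item Let $\kappa\in\widehat T^\Gamma$, let $H$ be the associated endoscopic group, and write $\varphi=\xi\circ\varphi^H$ with $\xi\colon{}^LH\to{}^LG$ a tame $L$-embedding. For every base point $j_0$ there is an explicit normalization of the transfer factor $\Delta$ such that
\[\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,S\Theta_{\varphi^H}(\gamma_H)=\sum_j\la\inv(j_0,j),\kappa\ra\,\Theta_{\pi_j}(\gamma)\]
for all strongly regular $\gamma\in G(k)$.
\end{enumerate}
\end{theorem}

As usual, $\xi$ exists after passing to a $z$-extension. We do not discuss which member of the packet is generic.

The passage from topologically unipotent elements to all elements follows the strategy of \cite{Kal11,Kal19,FKS23}. Function fields are reached by approximating them with highly ramified $p$-adic fields, as in \cite{Del84,LH24,BI26}. This is possible because our result in characteristic zero does not restrict the ramification.

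\subsection{Outline}
We fix conventions and construct $\lambda$ in \S\ref{sec:pre}. One step of Yu's construction is moved to the Lie algebra in \S\ref{sec:generic}, and Theorem \ref{thm:A} follows in \S\ref{sec:yu}. In \S\ref{sec:char} we express the whole character through Green distributions. Their transfer is the subject of \S\ref{sec:transfer}, and Theorem \ref{thm:B} is derived in \S\ref{sec:main}. Two statements of \S\ref{sec:transfer} are proved there only in characteristic zero; their proofs are completed in \S\ref{sec:close}.

\section{Preliminary}\label{sec:pre}

Let $\CO\supset\fp$ be the ring of integers of $k$ and its maximal ideal. Let $\bar k$ be a separable closure, $\Gamma$ its Galois group, and $\val$ the valuation with $\val(k^\times)=\mathbb Z$. Fix a character $\psi$ of $k$ which is trivial on $\fp$ but not on $\CO$.

\subsection{}
We must treat $G$, its endoscopic groups and their centralizer subgroups together. So we fix a $k$-torus $T$, split by a finite tame Galois extension $E$, and a $\Gamma$-stable reduced root datum $(X^*(T),\Phi,X_*(T),\Phi^\vee)$ with Weyl group $W$. We always assume that $p\nmid2|W|$, and that the span of $\Phi$ has no nonzero $\Gamma$-fixed vector.

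A \emph{subsystem} is a $\Gamma$-stable subset $\Psi\subseteq\Phi$ preserved by the group $W_\Psi$ generated by its reflections. Put $\fc_\Psi=(\Lie T)/W_\Psi$. A \emph{group of type $\Psi$} is a connected reductive $k$-group $G$ with a $\Gamma$-stable conjugacy class of embeddings $T_{\bar k}\to G_{\bar k}$ that identify the roots and coroots of $G$ with $\Psi$ and $\Psi^\vee$. These embeddings are called \emph{admissible}. Since $T$ is elliptic, some of them are defined over $k$ \cite[\S3.2]{Kal19}. Let $\CJ(G)$ be the finite set of their $G(k)$-conjugacy classes. The groups of type $\Psi$ are the inner forms of a quasi-split one, and all their maximal tori are tame.

Gothic letters denote $k$-points of Lie algebras. For $x$ in the building of $G$ we have the Moy--Prasad filtrations $G_{x,a}$ and $\fg_{x,a}$, and the reductive quotient $\mathsf G_x$. The set $\fg_{a+}=\bigcup_x\fg_{x,a+}$ is open and closed. It consists of the elements whose image in $\fc_\Psi$ comes from an element of $X_*(T)\otimes\bar k$ of valuation $>a$; see \cite{AD02}.

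Let $G_{0+}$ be the set of topologically unipotent elements of $G(k)$. The inertia coinvariants of $\pi_1(G)$ have no $p$-torsion. Hence an element $u\in G_{0+}$ fixing $x$ in the reduced building lies in $G_{x,0}$. Its image in $\mathsf G_x$ is unipotent, so
\begin{equation}\label{eq:move}
uG_{x,0+}\subseteq G_{y,0+}\quad\text{for suitable $y$ arbitrarily close to $x$.}
\end{equation}

\subsection{}
Fix a $W$-invariant symmetric form $\la\,,\ra$ on $\ft$ which is perfect on $X_*(T)\otimes\CO_E$ \cite[Proposition 4.1]{AR00}. It extends uniquely to an invariant form on the Lie algebra of every group of type $\Psi$. The lattices $\fg_{x,a}$ and $\fg_{x,(-a)+}$ are each other's annihilators for $\psi(\la\,,\ra)$. Nondegenerate subspaces carry their self-dual measures, and
\[\hat f(Z)=\int f(Y)\psi(\la Z,Y\ra)\,dY.\]
For a distribution $D$, define $\check D$ by $D(f)=\check D(\hat f)$. Let $w(\fg)$ be the Weil index of $Y\mapsto\psi(\frac12\la Y,Y\ra)$.

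Groups carry the Haar measures corresponding to those on their Lie algebras. Let $D_G$ be the Weyl discriminant. For regular semisimple $Y$, let $I(Y,f)$ be the orbital integral of $f$ multiplied by $|D_G(Y)|^{1/2}$. Likewise, the \emph{value} of an invariant distribution at a regular semisimple point means the value of the representing function multiplied by $|D_G|^{1/2}$.

\subsection{}
Choose $h\in\CO_E[X^*(T)]$ which is invariant under $W$, $\Gamma$ and inversion, and whose Taylor expansion at $1$ begins with $\frac12\la Y,Y\ra$. It exists by averaging, because $2|W|$ is a unit and $\CO_E$ contains an element of trace one. For $G$ of type $\Psi$, the function $h$ extends uniquely to a conjugation invariant function on $G$. Define $\lambda\colon G\to\Lie G$ by
\[\la\lambda(g),Z\ra=\tfrac{d}{d\varepsilon}\,h\bigl(g(1+\varepsilon Z)\bigr)\big|_{\varepsilon=0}.\]
This map is equivariant. It satisfies $\lambda(g^{-1})=-\lambda(g)$ and $d\lambda_1=\mathrm{id}$. By equivariance it restricts to the corresponding map on the connected centralizer of a semisimple element, and on twisted Levi subgroups. Its restriction to $T$ does not depend on $\Psi$.

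For a twisted Levi subgroup $L$, let $(L,G)_{y,a,b}$ be Yu's group of depth $a$ along $L$ and depth $b$ along the other roots.

\begin{lemma}\label{lem:log}
\begin{enumerate}
\item The map $\lambda$ is a measure preserving homeomorphism $G_{0+}\to\fg_{0+}$, with $\lambda(G_{y,a})=\fg_{y,a}$ for $a>0$.
\item If $g\in G_{y,a}$ and $g'\in G_{y,b}$ with $a,b>0$, then
\[\lambda(gg')\equiv\lambda(g)+\lambda(g')+\tfrac12[\lambda(g),\lambda(g')]\mod\fg_{y,(a+b)+}.\]
\item Let $y$ lie in the building of $L$, let $l\in L_{y,0+}$, and let $(a,b)$ be $(r,r/2)$ or $(r+,r/2+)$ with $r>0$. Then
\[\lambda\bigl(l\,(L,G)_{y,a,b}\bigr)=\lambda(l)+\fl_{y,a}+\fl^\perp_{y,b}.\]
\item If $t$ is topologically unipotent in a maximal torus and $\alpha$ is a root, then $d\alpha(\lambda(t))=(\alpha(t)-1)v$ with $\val(v-1)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work over a tame splitting field, with a maximal torus $S$ whose apartment contains $y$, and take Galois invariants at the end. The function $h$ extends to the Chevalley model. So, in coordinates on the big cell, $\lambda$, its inverse, and the group law in $\lambda$-coordinates are $S$-equivariant power series with integral coefficients. The quadratic term of the group law is $\frac12[\,,]$, since $\lambda$ is odd.

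A monomial in the component of weight $\beta$ has total weight $\beta$. Its depth at $y$ is therefore at least the sum of the depths of its factors. This gives (2), and shows that $\lambda$ takes the cosets of $G_{y,a}$ in $G_{y,0+}$ bijectively to those of $\fg_{y,a}$ in $\fg_{y,0+}$. Any two points lie in one apartment, and the same inverse series serves for both. So $\lambda$ is injective on $G_{0+}$, proving (1).

For (3) take $S\subseteq L$. A monomial in the $\fl$-component cannot have exactly one factor from $\fl^\perp$, while a monomial in the $\fl^\perp$-component has at least one. Applied to $\lambda^{\pm1}$ this gives the case $l=1$. Applied to the group law it gives the inclusion $\subseteq$ in general. Both sides are compact open sets of the same volume, so they are equal.

Finally, $d\alpha\circ\lambda$ changes sign under the reflection in $\alpha$. So it is divisible by $\alpha-1$ in the integral group ring, and the quotient has value $1$ at the identity. This gives (4).
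\end{proof}

For a function $f$ on $G(k)$, let $f^\lambda$ be $f\circ\lambda^{-1}$ on $\fg_{0+}$ and zero on the rest of $\fg$.

\section{Generic induction}\label{sec:generic}

Let $G$ be of type $\Psi$ and let $L\subseteq G$ be a twisted Levi subgroup, possibly equal to $G$. Let $r\ge0$ and $s=r/2$. Let $A\in\fl$ be a central element of depth $\ge-r$ with $\val d\alpha(A)=-r$ for all roots $\alpha$ outside $L$. Put
\[\fn=\fl^\perp,\qquad \fl_A=A+\fl_{(-r)+},\qquad c_A=|\det(\ad A\mid\fn)|^{1/2}.\]
Let $\pr\colon\fg\to\fl$ be the orthogonal projection.

\subsection{}
We begin with two standard facts from Harish-Chandra's descent.

\begin{lemma}\label{lem:proper}
If $C\subset\fg$ is compact, then the set of $g\in G(k)/L(k)$ such that $\Ad(g)\fl_A$ meets $C$ is relatively compact.
\end{lemma}

\begin{proof}
Over a splitting field choose a parabolic subgroup $LN$. Write $g=g_0nl$ with $g_0$ in a fixed hyperspecial subgroup, $n\in N$ and $l\in L$. If $Z\in\fl_A$ and $\Ad(g)Z\in C$, then $Z'=\Ad(l)Z$ and $\Ad(n)Z'-Z'$ are bounded. The coordinates of $n$ are integral polynomials in these two elements and in $\det(\ad Z'\mid\Lie N)^{-1}$. The last term has fixed absolute value. So $gL$ is bounded in $(G/L)(k)$, in which $G(k)/L(k)$ is closed.
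\end{proof}

Let $D$ be an invariant distribution on $\fl$ such that $\check D$ is supported in $\fl_A$. Define
\[(\Ind_L^GD)(f)=c_A\int_{G(k)/L(k)}\check D\bigl((\hat f\circ\Ad g)|_\fl\bigr)\,dg.\]
Given $f$, take $C=\operatorname{supp}\hat f$. Choose $\beta\in C_c^\infty(G(k))$ with $\int_{L(k)}\beta(gl)\,dl=1$ on the set in Lemma \ref{lem:proper}. Define $f_L\in C_c^\infty(\fl)$ by
\[\widehat{f_L}=c_A1_{\fl_A}\int_{G(k)}\beta(g)\,(\hat f\circ\Ad g)|_\fl\,dg.\]
Then, for regular semisimple $Z\in\fl_A$,
\begin{equation}\label{eq:HC}
(\Ind_L^GD)(f)=D(f_L),\qquad I(Z,\widehat{f_L})=I(Z,\hat f).
\end{equation}

\begin{lemma}\label{lem:thick}
Let $y$ lie in the building of $L$, and let $Z\in A+\fl_{y,(-r)+}$. If $r>0$, the uniform probability measure on $Z+\fl_{y,0}+\fn_{y,-s}$ is an average of $(L,G)_{y,r,s}$-conjugates of the one on $Z+\fl_{y,0}$. If $r=0$, the one on $Z+\fg_{y,0+}$ is an average of $G_{y,0+}$-conjugates of the one on $Z+\fl_{y,0+}$.
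\end{lemma}

\begin{proof}
Let $r>0$. Consider the two maps
\[(U,Z')\mapsto Z'+[U,A],\qquad(U,Z')\mapsto\Ad(\lambda^{-1}U)Z'\]
from $\fn_{y,s}\times(Z+\fl_{y,0})$ to $Z+\fl_{y,0}+\fn_{y,-s}$. The first is an affine bijection, since $\ad A$ maps $\fn_{y,a+r}$ onto $\fn_{y,a}$. If $U$ changes in depth $\ge a+r$ and $Z'$ in depth $\ge a$, then the difference of the two maps changes in depth $>a$. So the second map is the first followed by an isometry of the target, for the ultrametric defined by $y$. An isometry permutes the balls of each radius, so it preserves the measure. For $r=0$ use $\fn_{y,0+}\times(Z+\fl_{y,0+})$ in the same way.
\end{proof}

\subsection{}\label{sec:weil}
Let $r>0$ and let $x$ lie in the building of $L$. Let $L_x\subseteq L(k)$ be the stabilizer of its image in the reduced building of $G$. Put
\[J=(L,G)_{x,r,s},\qquad V=J/(L,G)_{x,r,s+},\qquad\psi_A(g)=\psi(\la A,\lambda(g)\ra).\]
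Then $V=\fn_{x,s}/\fn_{x,s+}$ is a symplectic $\BF_p$-space. By Lemma \ref{lem:log}, the map $z\mapsto(\bar z,\psi_A(z))$ is an $L_x$-equivariant homomorphism from $J$ to the Heisenberg group $V\times\mu_p$. Over a splitting field the same formula sends the root subgroups outside $L$ into $V\times1$. It is therefore Yu's special isomorphism \cite[\S\S10--11]{Yu01}. Let $\omega$ be the resulting Weil--Heisenberg representation of $L_x\ltimes J$.

Let $f$ be a function on $L(k)$, supported in $L_x$, with $f(ll')=f(l)\psi_A(l')$ for $l'\in L_{x,r}$. Define a function on $G(k)$, supported in $L_xJ$, by
\[\tilde f(lz)=f(l)\tr\omega(l,z),\qquad l\in L_x,\ z\in J.\]
Here is the main result of this section. Integrals over $J$ use the probability measure.

\begin{theorem}\label{thm:onestep}
The inverse Fourier transform of $f^\lambda$ is supported in $\fl_A$, and
\[\tilde f^\lambda(Y)=|V|^{1/2}\int_Jf^\lambda(\pr\Ad(z)Y)\,dz\qquad\text{for all }Y\in\fg.\]
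\end{theorem}

\begin{proof}
An element $lz$ is topologically unipotent if and only if $l$ is. By linearity we may thus assume that $f$ is supported on one coset $uL_{x,0+}$ with $u\in L_{0+}$. By \eqref{eq:move}, choose $y$ in the building of $L$ such that this coset lies in $P:=L_{y,0+}$. Take $y$ so close to $x$ that
\[\fg_{x,a+}\subseteq\fg_{y,a+}\subseteq\fg_{y,a}\subseteq\fg_{x,a}\qquad(a=0,s,r).\]
Put $N=(L,G)_{y,r+,s+}\subseteq J$ and $J'=L_{x,r}N$. Let $V^+$ be the image of $N$ in $V$. It is isotropic, and $V^0:=(V^+)^\perp/V^+=\fn_{y,s}/\fn_{y,s+}$. By Lemma \ref{lem:log}, $\psi_A$ is trivial on $N$ and is a character of $J'$.

The $N$-invariants of $\omega$ have dimension $|V^0|^{1/2}$. By \cite[Theorem 2.4]{Ger77}, the stabilizer of $V^+$ acts on them by the Weil representation of $V^0$ times a quadratic character. The group $P$ is pro-$p$ and acts trivially on $V^0$, so it acts trivially on these invariants. As $[J:J']=|V^0|^{1/2}|V|^{1/2}$, Frobenius reciprocity and a dimension count give
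\[\Ind_{P\ltimes J'}^{P\ltimes J}(1\ltimes\psi_A)\cong\omega^{\oplus|V^0|^{1/2}}.\]
Define $f^\sharp(ln)=f(l)$ for $l\in P$, $n\in N$, and $f^\sharp=0$ outside $PN$. This is well defined because $\psi_A$ is trivial on $P\cap N=L_{y,r+}$. Since $PN\cap J=J'$, the formula for an induced character gives
\begin{equation}\label{eq:sharp}
\tilde f(g)=|V|^{1/2}\int_Jf^\sharp(zgz^{-1})\,dz.
\end{equation}

By Lemma \ref{lem:log}(3),
\[(f^\sharp)^\lambda(Y)=f^\lambda(\pr Y)\,1_{\fn_{y,s+}}(Y-\pr Y).\]
By Lemma \ref{lem:log}(2), $f^\lambda$ is supported in $\fl_{y,0+}$ and transforms under $\fl_{y,r}$ by $\psi(\la A,\cdot\ra)$. So it is a linear combination of Fourier transforms of the uniform probability measures on cosets $Z+\fl_{y,0}\subseteq A+\fl_{y,(-r)+}$. This proves the assertion on supports. Moreover, $f^\lambda\circ\pr$ is the Fourier transform on $\fg$ of the same combination of measures. The function $(f^\sharp)^\lambda$ is obtained by replacing each $Z+\fl_{y,0}$ with $Z+\fl_{y,0}+\fn_{y,-s}$. As $(L,G)_{y,r,s}\subseteq J$, Lemma \ref{lem:thick} shows that the two functions have the same average over $J$. Now apply \eqref{eq:sharp}.
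\end{proof}

\section{Springer's hypothesis in arbitrary depth}\label{sec:yu}

\subsection{}\label{sec:howe}
Let $\phi$ be a character of $T(k)$. It has a Howe factorization \cite[Proposition 3.6.7]{Kal19}, whose factors may be taken trivial on the derived groups (see \cite[\S4]{INY25}). We record it in a form that does not mention $G$. It consists of:
\begin{itemize}
\item Levi subsystems $\emptyset=\Phi^{-1}\subseteq\Phi^0\subseteq\dots\subseteq\Phi^d=\Phi$, and numbers $0=r_{-1}<r_0<\dots<r_{d-1}$;
\item a depth zero character $\phi_{-1}$ of $T(k)$, and characters $\phi_i$ of $D^i(k)$ for $0\le i\le d$, with $\phi=\prod_i\phi_i$, where $D^i$ is the quotient of $T$ by the subtorus generated by the coroots of $\Phi^i$;
\item elements $X_i\in\ft_{-r_i}$ for $0\le i<d$, killed by $\Phi^i$, such that $\phi_i=\psi_{X_i}$ on $T(k)_{r_i}$ and $\val d\alpha(X_i)=-r_i$ for $\alpha\in\Phi^{i+1}\smallsetminus\Phi^i$.
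\end{itemize}
For the rest of the paper we assume:
\begin{itemize}
\item[(a)] the inertia group preserves a positive system of $\Phi^0$;
\item[(b)] there is $X_{-1}\in\ft_0$ with $\val d\alpha(X_{-1})=0$ for all $\alpha\in\Phi^0$.
\end{itemize}
Condition (a) is part of the definition of a regular pair in \cite{Kal19}. It implies (b) when $2q\ge|\Phi^0|$. Indeed, each $\alpha\in\Phi^0$ pairs to $1$ or $2$ with the sum of the coroots in its inertia orbit, so it is nonzero on $\ft_0/\ft_{0+}$. A vector space over $\BF_q$ is not a union of $q$ proper subspaces.

Put $X=X_{-1}+\dots+X_{d-1}$, and $r_\alpha=r_i$ for $\alpha\in\Phi^{i+1}\smallsetminus\Phi^i$. Then $\val d\alpha(X)=-r_\alpha$.

\subsection{}\label{sec:construction}
Let $G$ be of type $\Psi$. Let $j$ be an admissible embedding over $k$, by which we regard $T$ as a subgroup. Let $x$ be the point of $T$ in the reduced building. Let $G^i\supseteq T$ be the subgroup with roots $\Psi\cap\Phi^i$. We view $\phi_i$ as a character of $G^i(k)$ through $G^i\to D^i$. Put
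\[K^{-1}=T(k),\qquad J^0=G^0_{x,0},\qquad J^i=(G^{i-1},G^i)_{x,r_{i-1},r_{i-1}/2}\ \ (i\ge1),\]
and $K^i=K^{i-1}J^i$. For $i\ge1$ let $V_i$ and $\omega_i$ be as in \S\ref{sec:weil}, with $A=X_{i-1}$.

Write $\mathsf G=\mathsf G^0_x$, and let $\mathsf T\subseteq\mathsf G$ be the maximal torus given by $T$. Let $\rho_{-1}$ be the Deligne--Lusztig virtual representation $\pm R_{\mathsf T}^{\mathsf G}(\phi_{-1})$ of positive dimension, extended to $K^0$ as in \cite[\S3.4]{Kal19}. Define virtual representations $\rho_i$ of $K^i$ by
\[\rho_0=\phi_0\otimes\rho_{-1},\qquad\rho_i(lz)=\phi_i(lz)\,\rho_{i-1}(l)\otimes\omega_i(l,z)\quad(l\in K^{i-1},\ z\in J^i).\]
Let $\pi(j,\phi)$ be the compact induction of $\rho_d$ to $G(k)$. If $G^{i-1}=G^i$ with $i\ge1$, then the $i$th step is just a twist. Merging such steps gives a Howe factorization for $\Psi$. So $\pi(j,\phi)$ is the representation that Yu's construction attaches to $(jT,\phi)$. If $\rho_{-1}$ is a cuspidal representation, then $\pi(j,\phi)$ is a finite sum of irreducible supercuspidal representations \cite{Yu01,Fin21}.

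For $i\ge0$ extend $\tr\rho_i$ by zero to $G^i(k)$ and put $F_i=(\tr\rho_i)^\lambda$. This function does not depend on $\phi_{-1}$. Put
\[F_{-1}=1_{\ft_0}\,\psi(\la X_{-1},\cdot\ra),\qquad m_0=\dim\rho_{-1},\qquad m_i=|V_i|^{1/2}\ \ (i\ge1).\]

\begin{theorem}\label{thm:springer}
For $0\le i\le d$ and $Y\in\fg^i$ we have
\[F_i(Y)=m_i\,\phi_i^\lambda(Y)\int_{J^i}F_{i-1}(\pr\Ad(z)Y)\,dz,\]
where $\pr\colon\fg^i\to\fg^{i-1}$. The inverse Fourier transform of $F_{i-1}$ is supported in $X_{i-1}+\fg^{i-1}_{(-r_{i-1})+}$.
\end{theorem}

\begin{proof}
For $i\ge1$, the group $G^{i-1}_{x,r_{i-1}}$ acts on $\rho_{i-1}$ by $\psi_{X_{i-1}}$. So Theorem \ref{thm:onestep} applies to $f=\tr\rho_{i-1}$.

Let $i=0$. The vertex $x$ becomes hyperspecial over a finite extension, so $\lambda$ reduces to an equivariant map $\mathsf G\to\Lie\mathsf G$ with differential the identity. By (b), the reduction of $X_{-1}$ has centralizer $\mathsf T$. Springer's hypothesis in the form \cite[Theorem A.1]{KV06} says that, for topologically unipotent $u\in G^0_{x,0}$,
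\begin{equation}\label{eq:KV}
\tr\rho_{-1}(u)=q^{-\frac12\dim\mathsf G/\mathsf T}\sum_{g\in\mathsf G(\BF_q)/\mathsf T(\BF_q)}\psi(\la\Ad(g)X_{-1},\lambda(u)\ra).
\end{equation}
Thus $F_0/m_0$ is $\phi_0^\lambda$ times the $J^0$-average of the Fourier transform of the uniform probability measure on $X_{-1}+\fg^0_{x,0+}$. By Lemma \ref{lem:thick} we may replace this coset with $X_{-1}+\ft_{0+}$. The Fourier transform of the new measure is $F_{-1}\circ\pr$.
\end{proof}

When $T$ is unramified and $q$ is large, the representation of $G_{x,0}$ induced from $\rho_d$ is a deep level Deligne--Lusztig representation, up to sign and a quadratic twist of $\phi$ \cite{CO25}. So Theorem \ref{thm:springer} extends the Springer hypothesis of \cite{CO25,INY25} to fields and depths for which there is no exponential.

\subsection{}
Define the Green distributions on $\fg^i$ by
\[Q_i(f)=\sum_{g\in G^i(k)/K^i}\int_{\fg^i}F_i(Y)f(\Ad(g)Y)\,dY,\]
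and write $Q^G_j=Q_d$. If $\pi(j,\phi)$ is admissible, then $Q_j^G$ is the transport of its character by $\lambda$.

\begin{theorem}\label{thm:green}
The sum defining $Q_i(f)$ has finitely many nonzero terms. For $0\le i\le d$ we have $Q_i=\phi_i^\lambda\cdot\Ind_{G^{i-1}}^{G^i}Q_{i-1}$, where the induction is taken with $A=X_{i-1}$.
\end{theorem}

\begin{proof}
Choose a discrete subgroup $\Lambda$ of the centre of $G(k)$ with $T(k)/\Lambda$ compact. Write $L=G^{i-1}$ and $f'=\phi_i^\lambda f$, and put
\[\Xi(g)=\check F_{i-1}\bigl((\widehat{f'}\circ\Ad g)|_\fl\bigr),\qquad g\in G^i(k).\]
By Theorem \ref{thm:springer}, the term of $Q_i(f)$ indexed by $g$ is $m_i\int_{J^i}\Xi(gz)\,dz$. The function $\Xi$ is left invariant under an open subgroup. It has compact support modulo $L(k)$ by Lemma \ref{lem:proper}. By induction on $i$, it has compact support modulo $\Lambda$ on each coset of $L(k)$. So it has compact support modulo $\Lambda$, which proves finiteness. Integrating in stages, we get
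\[Q_i(f)=m_i\frac{\vol(K^{i-1}/\Lambda)}{\vol(K^i/\Lambda)}\int_{G^i(k)/L(k)}\check Q_{i-1}\bigl((\widehat{f'}\circ\Ad g)|_\fl\bigr)\,dg.\]

It remains to see that the constant is $c_A$. For $i\ge1$, the ratio of volumes is $\vol(\fn_{x,s})^{-1}$ with $s=r_{i-1}/2$. Self-duality gives
\[1=\vol(\fn_{x,s})\vol(\fn_{x,(-s)+})=c_A^2\vol(\fn_{x,s})^2/|V_i|,\]
as required. For $i=0$ we have $c_A=1$ and $T(k)\cap G^0_{x,0}=T(k)_0$ \cite[\S3.4]{Kal19}. Also $\vol(G^0_{x,0})=|\mathsf G(\BF_q)|q^{-\frac12\dim\mathsf G}$, and similarly for $T$. So the ratio of volumes is $1/m_0$, by \eqref{eq:KV} at $u=1$.
\end{proof}

The distribution $\check Q^G_j$ is supported in the closure of the conjugates of a compact set. Hence $Q_j^G$ is a locally constant function on the regular semisimple set. This holds in any characteristic, as does the corresponding fact for admissible characters \cite[Appendices A and B]{AD04}.

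\section{A character formula}\label{sec:char}

\subsection{}
We recall the signs of \cite[\S4]{Kal19}. For $\alpha\in\Phi$, let $k_\alpha\supseteq k_{\pm\alpha}$ be the fields of definition of $\alpha$ and of $\{\pm\alpha\}$, with residue fields $\mathbf k_\alpha\supseteq\mathbf k_{\pm\alpha}$. Call $\alpha$ \emph{symmetric} if $k_\alpha\ne k_{\pm\alpha}$, and then \emph{ramified} or \emph{unramified} according to this extension. For symmetric $\alpha$ let $\sgn_\alpha$ be the associated quadratic character of $k_{\pm\alpha}^\times$. Let $\nu_\alpha$ be the Weil index of $\psi\circ\tr_{k_{\pm\alpha}/k}\circ N_{k_\alpha/k_{\pm\alpha}}$. It is Langlands' constant, and $\nu_\alpha^2=\sgn_\alpha(-1)$. Put $H_\alpha=d\alpha^\vee(1)$.

Let $\chi_\alpha$ be the character of $k_\alpha^\times$ which is trivial for asymmetric $\alpha$, and is the unramified quadratic character for unramified symmetric $\alpha$. For ramified symmetric $\alpha$, it is the tame extension of $\sgn_\alpha$ with
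\[\chi_\alpha(2\la X,H_\alpha\ra)=\nu_\alpha.\]
These are the $\chi$-data of \cite[(4.7.2)]{Kal19}. For $t\in T(k)$ put $\Psi_t=\{\alpha\in\Psi:\alpha(t)=1\}$ and
\[\delta_\Psi(t)=\prod_{\alpha\in(\Psi\smallsetminus\Psi_t)_{\rm sym}/\Gamma}\chi_\alpha\Bigl(\frac{\alpha(t)-1}{d\alpha(X)}\Bigr).\]

Let $G$ and $j$ be as in \S\ref{sec:construction}. Let $\fg_{[\alpha]}\subseteq\fg$ be the subspace given by the roots in $\pm\Gamma\alpha$. Let $V_\alpha$ be its graded piece at $x$ of degree $r_\alpha/2$. For symmetric $\alpha$, choose a root vector $E_\alpha$ over $k_\alpha$, with conjugate $E_{-\alpha}$ over $k_{\pm\alpha}$. Write $[E_\alpha,E_{-\alpha}]=b_\alpha H_\alpha$. The sign $f_\alpha=\sgn_\alpha(b_\alpha)$ is the toral invariant.

Define $\epsilon_j(t)$ as the product, over the orbits of $\Gamma\times\{\pm1\}$ in $\Psi\smallsetminus\Phi^0$, of the following factors:
\begin{itemize}
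\item if $\alpha$ is asymmetric and $V_\alpha\ne0$, the quadratic character of $\mathbf k_\alpha^\times$ at $\alpha(t)$;
\item if $\alpha$ is unramified symmetric and $V_\alpha\ne0$, the quadratic character of the norm one subgroup of $\mathbf k_\alpha^\times$ at $\alpha(t)$;
\item if $\alpha$ is ramified symmetric and $\alpha(t)$ reduces to $-1$, the sign $f_\alpha$.
\end{itemize}
This is the depth zero character $\epsilon^{\rm ram}\epsilon_{f,\rm ram}$ of \cite{Kal19}. Put
\[\pi_j=\pi(j,\phi\epsilon_j).\]
We say that $\phi$ is \emph{cuspidal for $G$} if, for every $j$, the $\rho_{-1}$ attached to $\phi_{-1}\epsilon_j$ is a cuspidal representation.

\subsection{}
Call a semisimple element $\sigma\in G(k)$ \emph{finite} if its image in the adjoint group has finite order prime to $p$. The next theorem replaces the character formula of \cite{FKS23}, with $Q^M_{j'}$ in the place of the Fourier transform of an orbital integral. For unramified $T$, a formula of this kind on the parahoric subgroup appears in \cite{CO25}.

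\begin{theorem}\label{thm:char}
Let $\phi$ be cuspidal for $G$. Let $\sigma\in G(k)$ be finite, with connected centralizer $M$. Let $u\in M_{0+}$ be such that $\sigma u$ is regular semisimple. Then
\[\Theta_{\pi_j}(\sigma u)=\frac{w(\fm)}{w(\fg)}\sum_{j'}\delta_\Psi(t')\,\phi(t')\,Q^M_{j'}(\lambda(u)).\]
Here $j'$ runs over the $M(k)$-classes of $G(k)$-conjugates of $j$ with image in $M$. We have written $t'=j'^{-1}(\sigma)$, and $j'$ makes $M$ a group of type $\Psi_{t'}$.
\end{theorem}

\begin{proof}
Write $K=K^d$. Let $\vartheta$ be the character of the $\rho_d$ attached to $\phi\epsilon_j$, extended by zero. Put $\Sigma=\{g\in G(k):g^{-1}\sigma g\in T(k)\}$. For $g\in\Sigma$, the embedding $\Ad(g)\circ j$ lands in $M$. Let $K_g\subseteq M(k)\cap gKg^{-1}$ and $\vartheta_g$ be the group $K^d$ and the function $\tr\rho_d$ attached to it. The sets $K_gg$ partition $\Sigma$. Put $\eta(t)=w(\fm)w(\fg)^{-1}\delta_\Psi(t)\phi(t)$. We claim that
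\begin{equation}\label{eq:claim}
\vartheta(g_0^{-1}\sigma ug_0)=\sum_{K_gg\,\subseteq\,\Sigma\cap g_0K}\eta(g^{-1}\sigma g)\,\vartheta_g(u)
\end{equation}
for all $g_0\in G(k)$ and $u\in M_{0+}$.

\emph{Step 1: the claim implies the theorem.} The embeddings $j'$ are indexed by $M(k)\backslash\Sigma$, and the parts contained in $M(k)g$ by $M(k)/K_g$. Integrate \eqref{eq:claim} against a test function $f$ on the regular part of $M_{0+}$, and sum over $g_0\in G(k)/K$. By Theorem \ref{thm:green} only finitely many terms are nonzero, and the sum is $\sum_{j'}\eta(t')Q^M_{j'}(f^\lambda)$.

Now let $U$ be a compact open subgroup of $G(k)$, with its probability measure. The map $(g,u)\mapsto g\sigma ug^{-1}$ on $U\times M_{0+}$ is a submersion, so it pushes $f$ to a test function on $G(k)$. The trace of this function on $\pi_j$ is given by the formula for an induced character. Grouping the cosets $g_0K$ into $U$-orbits shows that it is the same sum. Finally, $|D_G(\sigma u)|=|D_M(\lambda(u))|$.

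\emph{Step 2: the claim, up to sign.} We may take $g_0=1$. Since $K$ is open and contains the centre $Z$ of $G(k)$, taking high $p$-power powers shows that $\sigma u\in K$ if and only if $\sigma,u\in K$. Otherwise both sides vanish, so we assume this.

The group $P=G^0_{x,0+}J^1\cdots J^d$ is pro-$p$ and normal in $K$, and $K/P=K^0/G^0_{x,0+}$. We use two facts on coprime action. Elements of $K/Z$ of order prime to $p$ which agree modulo $P$ are conjugate under $P$. A $\sigma$-stable coset of a $\sigma$-stable pro-$p$ group contains a fixed point. By the first fact we may assume $\sigma\in K^0$. By the second, $u=u_0z_1\cdots z_d$, where $u_0\in K^0$ and $z_i\in J^i$ all commute with $\sigma$. The element $u_0$ is topologically unipotent.

Let $\mathsf M$ be the connected centralizer of $\sigma$ in $\mathsf G$. The Deligne--Lusztig character formula for $\rho_{-1}$ \cite[\S3.4]{Kal19} reads
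\begin{equation}\label{eq:DL}
\tr\rho_{-1}(\sigma u_0)=\varepsilon_{\mathsf G}\varepsilon_{\mathsf T}\sum_g(\phi_{-1}\epsilon_j)(g^{-1}\sigma g)\,Q^{\mathsf M}_{g\mathsf Tg^{-1}}(u_0).
\end{equation}
Here $\varepsilon$ is the parity of the split rank, and $Q$ is the classical Green function. The sum is over those $g\in\mathsf M(\BF_q)\backslash\mathsf G(\BF_q)$ for which $g^{-1}\sigma g\in T(k)$ modulo $P$. By the first fact, each such $g$ lifts to $\Sigma\cap G^0_{x,0}$. So both sides of \eqref{eq:claim} vanish if $\Sigma\cap K$ is empty.

Otherwise we may assume $\sigma\in T(k)$. Then $\mathsf M$ is the reductive quotient of $M^0_{x,0}$, we have $u_0\in M^0_{x,0}$, and the centralizer of $\sigma$ in $J^i$ is the group $J^i$ of $M$. Suppose $g,g'\in\Sigma\cap K$ agree modulo $P$. Then $g^{-1}\sigma g$ and $g'^{-1}\sigma g'$ differ by an element of $T(k)_{0+}$ of order prime to $p$, so they are equal. Hence $g'\in P^\sigma g\subseteq K_gg$. Also $K=G^0_{x,0}PT(k)$, and $T(k)\cap G^0_{x,0}=T(k)_0$. It follows that \eqref{eq:claim} and \eqref{eq:DL} have the same index set.

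Decompose $V_i=V_i^\sigma\oplus V_i'$ orthogonally. The first summand is the space $V_i$ of $M$. For $l\in K^{i-1}\cap M_{0+}$, the trace of $\omega_i(\sigma l,z_i)$ is the product of the trace of $(l,z_i)$ for $M$ and the Weil character of $\sigma l$ on $V_i'$. If $g$ is a symplectic automorphism of a $2n$-dimensional $\BF_p$-space with no fixed vector, its Weil character is the Legendre symbol
\begin{equation}\label{eq:weilchar}
\Bigl(\frac{(-1)^n\det(g-1)}{p}\Bigr);
\end{equation}
see \cite[\S2.2]{GH07}. As $l$ is unipotent on $V_i'$ and commutes with $\sigma$, the second factor does not depend on $l$. We obtain \eqref{eq:claim} with $\eta(t)$ replaced by $\phi(t)\epsilon_j(t)e(t)$. Here $e(t)$ is $\varepsilon_{\mathsf G}\varepsilon_{\mathsf M}$ times the Weil characters of $t$ on the spaces $V_i/V_i^t$.

\emph{Step 3: the sign.} We must show that $\epsilon_j(t)e(t)=w(\fm)w(\fg)^{-1}\delta_\Psi(t)$. This is essentially the computation of \cite[\S4.7]{Kal19}. Both sides are products over the orbits of $\Gamma\times\{\pm1\}$ in $\Psi\smallsetminus\Psi_t$. For the depth zero factor, recall that $\varepsilon_{\mathsf G}\varepsilon_{\mathsf T}$ is the parity of the number of symmetric Frobenius orbits of roots of $\mathsf G$. These correspond to the symmetric orbits in $\Psi\cap\Phi^0$ with $V_\alpha\ne0$. Put $w_\alpha=w(\fg_{[\alpha]})$.

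Let $\alpha$ be asymmetric. Then $\fg_{[\alpha]}$ is hyperbolic, so the factor on the right is $1$. If $r_\alpha>0$ and $V_\alpha\neq0$, then \eqref{eq:weilchar} is the quadratic character of $\mathbf k_\alpha^\times$ at $(\alpha(t)-1)^2/\alpha(t)$. It cancels against $\epsilon_j$.

Let $\alpha$ be unramified symmetric. If $r_\alpha>0$ and $V_\alpha\ne0$, then \eqref{eq:weilchar} is the quadratic character of $\mathbf k_{\pm\alpha}^\times$ at $(\alpha(t)-1)^2/\alpha(t)$. This is $-1$ exactly when $\alpha(t)$ is a square in the norm one group. So, for any $r_\alpha$, the factor on the left is $-1$ if $V_\alpha\ne0$ and $1$ otherwise. On the right, $\alpha(t)-1$ is a unit. Take $b\in k_{\pm\alpha}$ of valuation $-r_\alpha$. Then $w_\alpha\chi_\alpha(d\alpha(X))=w_\alpha\sgn_\alpha(b)$ is the Weil index of $\frac12\la bY,Y\ra$ on $\fg_{[\alpha]}$. For this form the lattices of depth $r_\alpha/2$ and $r_\alpha/2+$ are dual. So the index is the normalized Gauss sum on $V_\alpha$. If $V_\alpha\ne0$, the form on it is a norm form of $\mathbf k_\alpha/\mathbf k_{\pm\alpha}$, and the sum is $-1$.

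Let $\alpha$ be ramified symmetric. Then $r_\alpha>0$ by (a), and $\alpha(t)=-1$. The space $V_\alpha$ is zero, since otherwise it would be a line over $\mathbf k_\alpha=\mathbf k_{\pm\alpha}$ on which the symplectic form is symmetric. So the factor on the left is $f_\alpha$. Put $\ell=\frac12\la H_\alpha,H_\alpha\ra$. Then $\la E_\alpha,E_{-\alpha}\ra=b_\alpha\ell$, so $w_\alpha=f_\alpha\sgn_\alpha(\ell)\nu_\alpha$. Also $\la X,H_\alpha\ra=\ell\,d\alpha(X)$. The factor on the right is thus
\[w_\alpha^{-1}\chi_\alpha\Bigl(\frac{-4\ell}{2\la X,H_\alpha\ra}\Bigr)=f_\alpha\,\nu_\alpha^{-2}\sgn_\alpha(-1)=f_\alpha.\qedhere\]
\end{proof}

\section{Transfer of Green distributions}\label{sec:transfer}

\subsection{}
Fix $\kappa\in\widehat T^\Gamma$ and put $\Psi_\kappa=\{\alpha\in\Psi:\alpha^\vee(\kappa)=1\}$. Let $G$ be of type $\Psi$. The quasi-split group $H$ of type $\Psi_\kappa$ is an endoscopic group of $G$. We use the transfer factors of \cite{LS87} without the term $\Delta_{IV}$; for positive characteristic see \cite[\S6]{Dil23}. They are defined up to a scalar.

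The Lie algebra factor $\Delta(a,Y)$ depends on a regular semisimple $Y\in\fg$ and a point $a\in\fc_{\Psi_\kappa}(k)$ with the same image in $\fc_\Psi$. The group factor $\Delta(b,\gamma)$ depends on a strongly regular $\gamma\in G(k)$ and a point $b\in(T/W_{\Psi_\kappa})(k)$ with the same image in $T/W_\Psi$. It also depends on an $L$-embedding $\xi\colon{}^LH\to{}^LG$, which we take to be tame.

Identify a maximal torus $S$ of $G$ admissibly with one of $H$. Choose tame $\chi$-data for $S$, trivial on asymmetric roots. By definition, along $S$ we have
\begin{equation}\label{eq:torus}
\Delta(Y,Y)=c\prod_\alpha\chi_\alpha(d\alpha(Y)),\qquad\Delta(\gamma,\gamma)=c'\mu_S(\gamma)\prod_\alpha\chi_\alpha(\alpha(\gamma)-1).
\end{equation}
Here $c,c'$ are constants, $\alpha$ runs over the symmetric orbits of roots of $S$ outside $H$, and $\mu_S=\Delta_{III_2}$ is a character trivial on $S(k)_{0+}$.

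\begin{lemma}\label{lem:descent}
Let $j$ be an admissible embedding over $k$, and let $\sigma=j(t)$ be finite. Regard its connected centralizer $M$ as a group of type $\Psi_t$. There is a Lie algebra transfer factor $\Delta_M$ for $M$ and $\kappa$ such that
\[\Delta(t\lambda^{-1}(a),\sigma u)=\Delta_M(a,\lambda(u))\]
whenever $u\in M_{0+}$, the element $\sigma u$ is strongly regular, and $a\in\fc_{\Psi_t\cap\Psi_\kappa}(k)$ lies over $\lambda(u)$.
\end{lemma}

\begin{proof}[Proof in characteristic zero]
Take any $\Delta_M$. By \eqref{eq:torus} and Lemma \ref{lem:log}(4), the ratio of the two sides is constant as $u$ moves in one torus. By the descent theorem \cite[Theorem 1.6.A]{LS90}, its limit as $u\to1$ is the same for all tori and all admissible identifications.
\end{proof}

For a Lie algebra factor $\Delta$ and $j\in\CJ(G)$, put $\Delta(j)=\Delta(X,jX)$. Sums over $a$ below run over the points of $\fc_{\Psi_\kappa}(k)$ lying over $Y$.

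\begin{theorem}\label{thm:transfer}
For each subsystem $\Psi$ there is a function $SQ_\Psi$ on the regular locus of $\fc_\Psi(k)$, such that
\[w(\fg)\sum_{j\in\CJ(G)}\Delta(j)\,Q^G_j(Y)=\sum_a\Delta(a,Y)\,SQ_{\Psi_\kappa}(a)\]
for all $G$ of type $\Psi$, all $\kappa$, and all regular semisimple $Y\in\fg$. In particular, taking $\kappa=1$, we have $w(\fg)\sum_jQ_j^G(Y)=SQ_\Psi(Y)$.
\end{theorem}

\subsection{}
We say that $f'\in C_c^\infty(\fh)$ \emph{matches} $f\in C_c^\infty(\fg)$ if
\[\sum_{Y'}I(Y',f')=\sum_Y\Delta(a,Y)\,I(Y,f)\]
for all $G$-regular $a$. The sums run over the rational classes in $\fh$ and in $\fg$ corresponding to $a$. We use the following theorem of Waldspurger \cite{Wal97}, which is unconditional by \cite{Ngo10,Wal06}. It holds for every $p$-adic field, and it includes the case $\kappa=1$.

\begin{theorem}\label{thm:W}
Let $k$ have characteristic zero. Every $f$ has a matching function $f'$. If $f'$ matches $f$, then $w(\fh)\widehat{f'}$ matches $w(\fg)\hat f$.
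\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:transfer} in characteristic zero]
We show by induction on $i$ that, for all $\Psi\subseteq\Phi^i$, all $G$ and $\kappa$, and all matching $f,f'$,
\begin{equation}\label{eq:dist}
w(\fg)\sum_{j\in\CJ(G)}\Delta(j)\,Q_{i,j}(f)=w(\fh)\sum_{j\in\CJ(H)}Q_{i,j}(f').
\end{equation}
Here $Q_{i,j}$ is the distribution $Q_i$ attached to $j$. The case $G=H$ says that the right side depends only on the stable orbital integrals of $f'$. By the Weyl integration formula, \eqref{eq:dist} for $i=d$ gives the theorem, with $SQ_{\Psi_\kappa}=w(\fh)\sum_jQ^H_j$.

For $i=-1$ we have $G=H=T$, and there is nothing to prove. Let $i\ge0$. The functions $\phi_i^\lambda$ on $\fg$ and on $\fh$ are pulled back from one locally constant function on $\fc_\Psi(k)$. Indeed, $\lambda$ is the same on $T$ for both groups, and $T\to D^i$ is $W_\Psi$-invariant. So multiplication by $\phi_i^\lambda$ preserves matching. By Theorem \ref{thm:green}, it suffices to prove \eqref{eq:dist} with $\Ind Q_{i-1,j}$ in place of $Q_{i,j}$.

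Put $A=X_{i-1}$ and $\Psi'=\Psi\cap\Phi^{i-1}$. Let $A_\nu$ be representatives for the rational classes in $\fg$ geometrically conjugate to the elements $jA$. Their centralizers $L_\nu$ are groups of type $\Psi'$, and $\CJ(G)=\bigsqcup_\nu\CJ(L_\nu)$. In the same way we get subgroups $L'_\mu\subseteq H$ of type $\Psi'_\kappa$. Let $L^*$ be the quasi-split group of this type.

On $(\fl_\nu)_{A_\nu}$ the factor $\Delta$ agrees with a transfer factor $\Delta_\nu$ for $(L_\nu,L^*)$. The proof is that of Lemma \ref{lem:descent}: the ratio is constant along each torus by \eqref{eq:torus}, and its limit at $A_\nu$ is independent of the torus by the Lie algebra form of the descent theorem. By \eqref{eq:torus}, Lie algebra factors are invariant under central translations. As $X-X_i-\dots-X_{d-1}$ lies in $A+\ft_{(-r_{i-1})+}$, we get $\Delta_\nu(j)=\Delta(j)$.

Let $f_\nu=f_{L_\nu}$ and $f'_\mu=f'_{L'_\mu}$ be as in \eqref{eq:HC}. Choose functions $f_\nu^*$ and $f_\mu'^*$ on $\fl^*=\Lie L^*(k)$ matching them, for the factors $\Delta_\nu$ and $1$ respectively. Put
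\[v=\sum_\nu\frac{w(\fg)}{w(\fl_\nu)}f_\nu^*-\sum_\mu\frac{w(\fh)}{w(\fl'_\mu)}f_\mu'^*.\]
By Theorem \ref{thm:W}, the stable orbital integral of $w(\fl^*)\hat v$ at a $\Psi'$-regular point $a\in\fc_{\Psi'_\kappa}(k)$ is
\begin{equation}\label{eq:diff}
w(\fg)\sum_\nu\sum_Z\Delta_\nu(a,Z)I(Z,\widehat{f_\nu})-w(\fh)\sum_\mu\sum_{Z'}I(Z',\widehat{f'_\mu}).
\end{equation}
This is zero unless $a$ comes from some $\tilde a\in X_*(T)\otimes\bar k$ with $\val(\tilde a-A)>-r_{i-1}$, so assume that it does.

An element $Z\in\fg$ corresponding to $a$ equals $j(\tilde a)$ for an admissible $j$ over $\bar k$. The element $j(A)$ is independent of the choices, hence rational. So the rational classes of such $Z$ in $\fg$ are the disjoint union of the rational classes in the $\fl_\nu$. The same holds for $H$. By \eqref{eq:HC}, the expression \eqref{eq:diff} equals
\[w(\fg)\sum_Z\Delta(a,Z)I(Z,\hat f)-w(\fh)\sum_{Z'}I(Z',\widehat{f'}),\]
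with sums now in $\fg$ and $\fh$. This vanishes by Theorem \ref{thm:W}.

So all stable orbital integrals of $\hat v$ vanish, and by Theorem \ref{thm:W} for $L^*$ so do those of $v$. By induction, $w(\fl^*)\sum_{j\in\CJ(L^*)}Q_{i-1,j}(v)=0$. Apply the induction hypothesis to each term of $v$. The result is
\[w(\fg)\sum_\nu\sum_{j\in\CJ(L_\nu)}\Delta(j)\,Q_{i-1,j}(f_\nu)=w(\fh)\sum_\mu\sum_{j\in\CJ(L'_\mu)}Q_{i-1,j}(f'_\mu).\]
By \eqref{eq:HC}, this is the required identity.
\end{proof}

\section{Endoscopic character identities}\label{sec:main}

Let $G$ be of type $\Phi$. Let $\kappa$, $H$ and $\xi$ be as in \S\ref{sec:transfer}, and write $\Phi_H=\Phi_\kappa$. Fix a transfer factor $\Delta$ on the group. Lemma \ref{lem:descent} with $\sigma=1$ gives a Lie algebra factor, and hence numbers $\Delta(j)$. Let $\mu=\mu_T$ be computed with the $\chi$-data of \S\ref{sec:char}. By \eqref{eq:torus},
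\begin{equation}\label{eq:onT}
\Delta(t,j(t))=\Delta(j)\,\mu(t)\,\delta_\Phi(t)/\delta_{\Phi_H}(t)
\end{equation}
for strongly regular $t\in T(k)$. Put $\phi^H=\phi\mu^{-1}$. Its Howe factorization differs from that of $\phi$ only in $\phi_{-1}$. Let $\pi_j^H$ be the representations of $H(k)$ attached to $\phi^H$, and put $S\Theta^H=\sum_{j\in\CJ(H)}\Theta_{\pi^H_j}$.

\begin{theorem}\label{thm:main}
Let $k$ be any non-archimedean local field. Assume that $p\nmid2|W|$, that (a) and (b) of \S\ref{sec:howe} hold, and that $\phi$ and $\phi^H$ are cuspidal for $G$ and $H$. Then $\sum_{j\in\CJ(G)}\Theta_{\pi_j}$ and $S\Theta^H$ are constant on strongly regular stable classes. For every strongly regular $\gamma\in G(k)$,
\[\sum_b\Delta(b,\gamma)\,S\Theta^H(b)=\frac{w(\fg)}{w(\fh)}\sum_{j\in\CJ(G)}\Delta(j)\,\Theta_{\pi_j}(\gamma),\]
where $b$ runs over the stable classes in $H(k)$ related to $\gamma$.
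\end{theorem}

\begin{proof}
The characters are supported on elements which are compact modulo the centre. The centres of $G$ and $H$ have the same split part. So all terms vanish unless $\gamma$ is compact modulo the centre, which we now assume.

Let $S$ be the centralizer of $\gamma$. The topologically unipotent part of the image of $\gamma$ in the adjoint group lifts to some $u\in S(k)_{0+}$, since $p\nmid|\pi_1(G_{\rm ad})|$. Thus $\gamma=\sigma u$ with $\sigma$ finite. Let $M$ be the connected centralizer of $\sigma$, and put $Y=\lambda(u)$.

Let $\CI$ be the set of isomorphisms $\iota\colon S_{\bar k}\to T_{\bar k}$ whose inverse is admissible. It is a $W$-torsor with a compatible action of $\Gamma$. A \emph{block} is a $\Gamma$-stable subset of the form $c=W_{\Phi_t}\iota$, where $t=\iota(\sigma)$. Then $t=t_c$ depends only on $c$ and lies in $T(k)$. Blocks correspond to $\Gamma$-stable $M(\bar k)$-classes of admissible embeddings of $T$ in $M$. So a block makes $M$ a group of type $\Phi_{t_c}$; write $\CJ(M,c)$ for the resulting set $\CJ(M)$. By Theorem \ref{thm:char},
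\begin{equation}\label{eq:Gside}
\sum_{j\in\CJ(G)}\Delta(j)\Theta_{\pi_j}(\gamma)=\frac{w(\fm)}{w(\fg)}\sum_c\delta_\Phi(t_c)\phi(t_c)\sum_{j\in\CJ(M,c)}\Delta(j)\,Q^M_j(Y).
\end{equation}
With $\Delta(j)$ replaced by $1$, Theorem \ref{thm:transfer} turns this into
\begin{equation}\label{eq:stable}
\sum_{j\in\CJ(G)}\Theta_{\pi_j}(\gamma)=\frac1{w(\fg)}\sum_c\delta_\Phi(t_c)\,\phi(t_c)\,SQ_{\Phi_{t_c}}(c(Y)).
\end{equation}
Here $c(Y)\in\fc_{\Phi_{t_c}}(k)$ is the image of $\iota(Y)$ for $\iota\in c$. The right side depends only on $S$, $\CI$, $\sigma$ and $u$, and these are transported by stable conjugacy. This proves stability for $G$, and likewise for $H$.

The classes $b$ are the $\Gamma$-stable $W_{\Phi_H}$-orbits in $\CI$. Apply \eqref{eq:stable} to $H$ at each $b$, transporting the decomposition $\gamma=\sigma u$. We get a sum over the $\Gamma$-stable subsets $c'=W_{\Phi_t\cap\Phi_H}\iota$ of $\CI$, where again $t=\iota(\sigma)$. Each $c'$ lies in a unique $b$ and in a unique block $c$. The subsets $c'$ of a given block $c$ correspond to the points $a\in\fc_{\Phi_{t_c}\cap\Phi_H}(k)$ over $Y$.

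Let $\Delta_c$ be the factor $\Delta_M$ that Lemma \ref{lem:descent} attaches to $c$. Then Theorem \ref{thm:transfer} for $M$ gives
\begin{align*}
\sum_b\Delta(b,\gamma)S\Theta^H(b)&=\frac1{w(\fh)}\sum_c\delta_{\Phi_H}(t_c)\phi^H(t_c)\sum_a\Delta_c(a,Y)\,SQ_{\Phi_{t_c}\cap\Phi_H}(a)\\
&=\frac{w(\fm)}{w(\fh)}\sum_c\delta_{\Phi_H}(t_c)\phi^H(t_c)\sum_{j\in\CJ(M,c)}\Delta_c(j)\,Q^M_j(Y).
\end{align*}

It remains to compute $\Delta_c(j)$. Choose $v\in T(k)_{0+}$ with $t_cv$ strongly regular, and put
\[\Pi=\prod_{\alpha\in(\Phi_{t_c}\smallsetminus\Phi_H)_{\rm sym}/\Gamma}\chi_\alpha\bigl(d\alpha(\lambda(v))/d\alpha(X)\bigr).\]
By Lemma \ref{lem:descent} and \eqref{eq:torus}, $\Delta(t_cv,j(t_cv))=\Delta_c(j)\,\Pi$. By \eqref{eq:onT} and Lemma \ref{lem:log}(4), the same number equals $\Delta(j)\mu(t_c)\delta_\Phi(t_c)\delta_{\Phi_H}(t_c)^{-1}\,\Pi$. Therefore
\[\delta_{\Phi_H}(t_c)\,\phi^H(t_c)\,\Delta_c(j)=\delta_\Phi(t_c)\,\phi(t_c)\,\Delta(j).\]
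Comparison with \eqref{eq:Gside} gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We recall the construction of \cite[\S\S5.2--5.3]{Kal19}. A regular supercuspidal parameter determines $T$. It factors as $\varphi={}^Lj_\chi\circ\varphi_\phi$, where ${}^Lj_\chi\colon{}^LT\to{}^LG$ is the embedding of \cite{LS87} for the $\chi$-data of \S\ref{sec:char}, and $\varphi_\phi$ is the parameter of a character $\phi$. Condition (a) holds, and $\phi$ is cuspidal for $G$. The packet of $\varphi$ on $G(k)$ is $\{\pi_j\}_{j\in\CJ(G)}$. Condition (b) holds because $2q\ge|\Phi|$.

The parameter $\varphi^H$ is again regular supercuspidal, with the same torus. By the definition of $\Delta_{III_2}$, the embedding $\xi\circ{}^Lj^H_\chi$ is the twist of ${}^Lj_\chi$ by the parameter of $\mu$. So $\varphi^H$ corresponds to $\phi\mu^{-1}=\phi^H$. As $\mu$ has depth zero, the $\chi$-data attached to $\phi^H$ are the restriction of those attached to $\phi$. Thus $S\Theta_{\varphi^H}=S\Theta^H$.

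Take the sign convention for $\Delta$ in which $\Delta(j)=\la\inv(j_0,j),\kappa\ra\Delta(j_0)$. Normalize $\Delta$ by $\Delta(j_0)=w(\fh)/w(\fg)$, and apply Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
Requiring $\xi$ to be tame loses nothing. The Weil group splits over its wild inertia subgroup, so any $L$-embedding is the twist of a tame one by a cocycle in the centre of $\widehat H$. This twist multiplies $\Delta$ and $S\Theta_{\varphi^H}$ by mutually inverse characters of $H(k)$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} does not require the $\pi_j$ to be irreducible. For a supercuspidal parameter which is not regular, \cite{FKS23} uses other $\chi$-data and a twisted form of Yu's construction. By \cite[Theorem 3.4 and \S4.2]{FKS23}, the two changes together amount to the twist by $\epsilon_j$. So Theorem \ref{thm:main} also covers these packets, for $\kappa\in\widehat T^\Gamma$. As in \cite{FKS23}, elements of the centralizer outside $\widehat T^\Gamma$ are not treated.
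\end{remark}

\section{Proof of Lemma \ref{lem:descent} and Theorem \ref{thm:transfer} in positive characteristic}\label{sec:close}

\subsection{}
Let $k=k_\infty=\BF_q((\varpi))$. For $n\ge1$, let $k_n$ be obtained by adjoining $\varpi_n=p^{1/n}$ to the unramified extension of $\mathbb Q_p$ with residue field $\BF_q$. Then $\CO_{k_n}/\varpi_n^n=\CO/\varpi^n$. We put these fields into a family, as in \cite{LH24,BI26}. Teichm\"uller expansions give
\[\BK:=\bigsqcup_{n\le\infty}k_n=k\times(\mathbb N\cup\{\infty\}).\]
The fibrewise field operations are continuous for the product topology. Let $R$ be the ring of germs at $\infty$ of continuous sections. It is local with residue field $k$, and it is henselian by Newton's method. From now on $n$ is large.

An affine $R$-scheme $Z$ of finite presentation has fibres $Z_n$, and gives a locally compact space $Z(\BK)=\bigsqcup_nZ_n(k_n)$. A \emph{test function} is a locally constant function with compact support. If it vanishes for $n=\infty$, then it vanishes for large $n$. By Newton's method again, a smooth morphism is locally a projection on $\BK$-points. So it is open, and integration along its fibres against a gauge form preserves test functions. In particular, the integral of a test function over $Z_n(k_n)$ is independent of large $n$.

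A finite tame Galois extension $E/k$ lifts to $R$. It gives extensions $E_n/k_n$ with the same Galois group. There is an equivariant identification
\[E_n^\times/(1+\fp_{E_n})=E^\times/(1+\fp_E),\]
compatible with class field theory \cite{Del84}. A convergent sequence has eventually constant class in this quotient. For a torus $S$ split by $E$, the module $X_*(S)\otimes(1+\fp_E)$ is cohomologically trivial. Hence
\begin{equation}\label{eq:tame}
H^1(k_n,S_n)=H^1(k,S),\qquad S_n(k_n)/S_n(k_n)_{0+}=S(k)/S(k)_{0+}.
\end{equation}
These identifications are compatible with limits, and with the Tate--Nakayama and Langlands pairings.

Since $R$ is henselian, our reductive groups, the embeddings of tori in them, and points of smooth schemes all lift to $R$. So do $\la\,,\ra$, $h$ and the $X_i$, which are subject only to linear and open conditions. Choose $\psi_n$ equal to $\psi$ on $\varpi_n^{1-n}\CO_{k_n}/\varpi_n\CO_{k_n}$. The restriction of $\phi_i$ to $D^i(k)_{0+}$ factors through a finite quotient shared with $D^i_n(k_n)_{0+}$. Transport it, and extend it to $D^i_n(k_n)$. We obtain data as in \S\ref{sec:howe} over $k_n$. Tame $L$-embeddings and tame $\chi$-data are transported through the common tame Weil group.

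Weil indices are normalized integrals over large lattices, so they do not depend on $n$. The set $\CJ(G)$ is a torsor under the image of $H^1(k,T_{\rm sc})$ in $H^1(k,T)$. By \eqref{eq:tame}, lifting embeddings gives a bijection $\CJ(G)=\CJ(G_n)$.

\begin{lemma}\label{lem:contDelta}
Normalize the transfer factors over $k_n$ and $k$ to agree along one $R$-point. Then they form a locally constant function on the family of related regular pairs. This holds for groups and for Lie algebras.
\end{lemma}

\begin{proof}
It suffices to show that the factor is eventually constant along any other $R$-point. The definition in \cite{LS87} involves finitely many auxiliary choices: an inner twist, a pinning, conjugating elements and $a$-data. All tori involved are tame and all isogenies have degree prime to $p$. So over $k$ these choices can be made over a finite tame extension. They are points of smooth schemes, so they lift to the family. Use the same tame $\chi$-data for all $n$.

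Then $\Delta_I$ and $\Delta_{III_1}$ pair a fixed element of a dual torus with the classes of a convergent sequence of cocycles. The terms $\Delta_{II}$ and $\Delta_{III_2}$ evaluate fixed tame characters on convergent sequences. By \eqref{eq:tame}, each of the four terms is eventually equal to its value over $k$.
\end{proof}

\begin{lemma}\label{lem:contQ}
If $f=(f_n)$ is a test function on $(\Lie G)(\BK)$, then $Q^{G_n}_{j_n}(f_n)=Q^G_j(f_\infty)$ for large $n$.
\end{lemma}

\begin{proof}
We prove this for each $Q_i$ by induction. It is clear for $i=-1$. Write $G=G^i$ and $L=G^{i-1}$. By Theorem \ref{thm:green} and \eqref{eq:HC},
\[Q_i(f_n)=Q_{i-1}\bigl((\phi_i^\lambda f_n)_L\bigr).\]
It suffices to show that the arguments on the right can be chosen to form a test function.

The sets $\fg_{0+}$ and $\fl_A$ are open and closed in the family, since they are defined by valuations of invariant polynomials. The map $\lambda$ is \'etale on $G_{0+}$, so $\phi_i^\lambda$ is locally constant on the family. The Fourier transform preserves test functions. It remains to choose the functions $\beta$ of \S\ref{sec:generic} so that they form a test function. The bound in the proof of Lemma \ref{lem:proper} is uniform in $n$. So $\beta$ can be built from local sections of $G\to G/L$, provided that $\bigsqcup_nG_n(k_n)/L_n(k_n)$ is open and closed in $(G/L)(\BK)$.

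It is open by smoothness. Suppose that points $z_n$ of it converge to $z\in(G/L)(k)$. View $G/L$ as the orbit of $A$. Then $z=j'A$ for some admissible embedding $j'$ over $k$. Lift $j'$ to $R$. Since orbits are open in the family, $z_n$ is $G_n(k_n)$-conjugate to $j'_nA$. So the class of $j'_n$ comes from $\CJ(L_n)$. The map $\CJ(L)\to\CJ(G)$ is the same over $k$ and over $k_n$. Hence the class of $j'$ comes from $\CJ(L)$, and $z\in G(k)/L(k)$.
\end{proof}

\subsection{}
We now complete the two proofs.

\begin{proof}[Proof of Lemma \ref{lem:descent}]
Let $e$ be prime to $p$, with $\alpha(t)^e=1$ for all $\alpha\in\Psi$. The subgroup of $T$ defined by these equations is smooth, so $t$ lifts to an $R$-point of it. Lifting $j$ gives finite elements $\sigma_n=j_n(t_n)$, whose connected centralizers lift $M$. Take any factor $\Delta_M$ and any two pairs $(a,u)$, and lift them to $R$. Over $k_n$, the ratio $\Delta/\Delta_M$ takes the same value at both pairs, by the case of characteristic zero. By Lemma \ref{lem:contDelta}, the same is true over $k$.
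\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $f\in C_c^\infty(\fg)$ be supported on the regular semisimple set. The map from the $G$-regular semisimple set of $\fh$ to the $G$-regular locus of $\fc_{\Psi_\kappa}(k)$ is a surjective submersion. So there are functions $f'$ with $G$-regular support that match $f$; take any of them. Extend $f$ and $f'$ to test functions on the families of regular and $G$-regular elements.

The two sides of the matching condition are integrals along the fibres of smooth morphisms, with weights that are locally constant by Lemma \ref{lem:contDelta}. They are therefore test functions on the $G$-regular locus of $\fc_{\Psi_\kappa}(\BK)$. They agree for $n=\infty$, so $f'_n$ matches $f_n$ for large $n$. Thus \eqref{eq:dist} holds for $f_n,f'_n$ and $i=d$. By Lemmas \ref{lem:contDelta} and \ref{lem:contQ}, it holds for $f,f'$.

Taking $G=H$ shows that $w(\fh)\sum_jQ^H_j$ is constant on regular stable classes. This defines $SQ_{\Psi_\kappa}$. The Green distributions are locally constant functions on the regular semisimple set. So the Weyl integration formula, applied to all $f$ as above, gives the theorem.
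\end{proof}

\end{document}
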